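# The Streaming $k$-Edit Problem: Almost Optimal Space and Almost Linear Total Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We study pattern matching with up to $k$ edits, for a pattern of length $m$ and a streaming text of length $n$. For mismatches, Golan, Kociumaka, Kopelowitz, and Porat [CPM 2020] showed that near-optimal space and near-linear total time are achievable together once $m\ge k^2$. No such result was known for edits, where the best streaming algorithm, by Bhattacharya and Koucký [ICALP 2023], uses $\tilde O(k^2)$ space and $\tilde O(nk^2)$ total time.

We reduce the total time to $\tilde O(n+\min(nk,\,nk^4/m))$ within the same space. Up to logarithmic factors, these are the offline bounds of Landau–Vishkin and Cole–Hariharan. At the price of an $n^{o(1)}$ factor in time, we also reduce the space to $k\cdot n^{o(1)}$. Hence, for $k\le m^{1/4}$, one algorithm is optimal in both space and total time up to $n^{o(1)}$ factors. Distances are reported exactly and without delay.

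## 1 Introduction

The edit distance $\mathrm{ed}(X,Y)$ is the least number of insertions, deletions, and substitutions that turn $X$ into $Y$. In the *$k$-edit problem*, we are given a pattern $P$ of length $m$, a text $T$ of length $n$, and a threshold $k$. For each position $t$ we must report
$$e(t)=\min\Big(k+1,\ \min_{a\le t}\mathrm{ed}(P,T[a..t))\Big).$$
Offline, Landau and Vishkin [LV89] solved the problem in $O(nk)$ time, and Cole and Hariharan [CH02] in $O(n+nk^4/m)$ time. Up to logarithmic factors, the exponent $4$ has since been lowered to $3.5$ [CKW22] and recently to $3$ [Koc26]. So the offline problem takes near-linear time whenever $m$ exceeds a fixed power of $k$.

**The streaming model.** The pattern is preprocessed, and then $T$ arrives one letter at a time. The value $e(t)$ is due as soon as $T[0..t)$ has arrived. Everything retained about $P$ or $T$ counts as space.

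For mismatches, work starting with Porat and Porat [PP09] led to $\tilde O(k)$ space and $\tilde O(\sqrt k)$ time per letter [CKP19]. Golan, Kociumaka, Kopelowitz, and Porat [GKKP20] then studied the *total* time. Their tradeoff gives, in particular, $\tilde O(k)$ space with $\tilde O(n+nk^2/m)$ total time.

For edits, Starikovskaya [Sta17] obtained $\tilde O(\sqrt m\cdot\mathrm{poly}(k))$ space. Kociumaka, Porat, and Starikovskaya [KPS21] achieved $\tilde O(k^5)$ space and $\tilde O(k^8)$ amortized time per letter. Bhattacharya and Koucký [BK23b] improved both bounds to $\tilde O(k^2)$. All these time bounds are polynomial in $k$ per letter, however long the pattern is.

**Question 1.** Can the streaming $k$-edit problem be solved in $\tilde O(n+\mathrm{poly}(k)\cdot n/m)$ total time?

**Space usage.** As for mismatches, $\Omega(k)$ bits are necessary. Koucký and Saks [KS24] gave sketches of size $k\cdot n^{o(1)}$ for the edit distance of two whole strings. This suggests a stronger goal.

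**Question 2.** Can almost linear total time and almost optimal space be achieved together?

**Our results.** The answer to both questions is yes.

**Theorem 1.** *Let $1\le k<m\le n$. There are randomized streaming algorithms for the $k$-edit problem that use*

*(a) $\tilde O(k^2)$ space and $\tilde O\big(n+\min(nk,\frac{nk^4}{m})\big)$ total time;*

*(b) $\tilde O(k\eta)$ space and $\tilde O\big(\eta\cdot(n+\min(nk,\frac{nk^4}{m}))\big)$ total time, where $\eta=2^{O(\sqrt{\log m\,\log\log n})}$.*

*With high probability, they report every value $e(t)$ correctly and without delay.*

Part (a) improves the total time of [BK23b] by a factor of about $k$ or more in all cases, and by about $k^2$ when $k\le m^{1/4}$. As in [GKKP20], the pattern is preprocessed offline, in polynomial time. We do not bound the worst-case time per letter, and we do not reach the offline exponent $3$.

## 2 Algorithmic Overview and Organization

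We use a word RAM with $\Theta(\log n)$-bit words and a polynomial-size alphabet. The notation $\tilde O$ hides powers of $\log n$. *With high probability* (whp) means with probability $1-n^{-c}$ for any chosen constant $c$. The strings that we compare are fragments of $P$ or $T$ of length at most $3m$, sometimes padded. There are polynomially many of them, so whp statements hold for all of them at once.

An alignment is a monotone path in the edit graph. If it takes $P$ to $T[a..t)$ at cost at most $k$, then each of its points $(i,j)$ satisfies
$$|j-(t-m+i)|\le k. \tag{1}$$
A fragment is *intact* if the alignment matches it exactly with a fragment of the other string. Among disjoint fragments, at most $k$ are not intact.

We measure compressibility by $\delta(X)=\max_\ell d_\ell(X)/\ell$, where $d_\ell(X)$ counts the distinct length-$\ell$ substrings of $X$. An *LCE query* returns the length of the longest common prefix, or suffix, of two fragments.

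### 2.1 Overview

Let $\kappa$ be the space budget.

**Blocks.** Following [BK23a, BK23b], we cut $P$ and $T$ into compressible blocks so that a given occurrence is likely to align block with block. We expect only $O(n/\kappa)$ cuts, so we can afford $\tilde O(\kappa)$ time per block. The cuts are defined by sampled substrings and are found in near-linear time (Section 3). Sampled substrings also delimit blocks in the offline algorithm of [WE26].

**Encodings.** Each block is mapped to $\tilde O(\kappa)$ bits. Similar blocks get similar encodings, and the differing bits determine their edit distance. The architecture is that of Koucký and Saks [KS24]: a hierarchy of cuts, with grammars labelled by fingerprints based on the Ostrovsky–Rabani embedding [OR07]. Section 4 gives a version that runs in almost linear time and $\tilde O(\kappa)$ space.

**The pattern has cuts.** A streaming mismatch algorithm compares the sequences of encodings. Computing an exact distance takes about $k^2$ time, which is too much to spend on every block. We postpone these computations until a whole candidate occurrence has been seen, and we keep $O(k)$ results in a cache. Periodicity then limits the cache misses to $O(k^2)$ per $m$ letters (Section 5).

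**The pattern has no cuts.** Now the pattern and the current text block both fit in memory. Section 6 gives an online algorithm with the Cole–Hariharan running time and $O(k)$ extra space. It adapts the locked fragments of [CH02, CKW20].

### 2.2 Standard tools

We use Karp–Rabin fingerprints for strings. For a set $S$ of $\tilde O(1)$-bit integer keys, we use the fingerprint $\chi(S)=\sum_{x\in S}\xi^x$, with $\xi$ random in a sufficiently large field $\mathbb F_{2^w}$, $w=\tilde O(1)$. Whp, distinct sets have distinct fingerprints.

A *sampler of rate $\rho$* keeps each key with probability $\rho$, using $O(\log n)$-wise independence. Whp it keeps some key of any fixed set of size at least $C\rho^{-1}\log n$, for a large constant $C$ [SSS95].

The next structure is a variant of invertible Bloom lookup tables [GM11].

**Lemma 2.** *For every capacity $g$ there is a random $\mathbb F_2$-linear map from sets of keys to* tables *of $\tilde O(g)$ bits, in which a key affects $\tilde O(1)$ bits. Given the $w$ nonzero bits of the table of a fixed set $S$, a decoder runs in $\tilde O(w)$ time and returns at most $w$ keys or fails. Whp, it either returns $S$ or fails, and it does not fail if $|S|\le g$.*

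*Proof.* Hash the keys into $2g$ buckets, pairwise independently, and repeat this $O(\log n)$ times. Each bucket stores the XOR of its keys and their set fingerprint. The table also stores $\chi(S)$. The fingerprints identify the singleton buckets. The decoder collects their keys and checks the result against $\chi(S)$. If $|S|\le g$, each key is alone in some bucket whp. ∎

**Fact 3** ([NIIBT16, RRRS13]). *A constant number of strings can be maintained under insertions and deletions of letters, with access and LCE queries, in $\tilde O(1)$ time per operation. The space is $\tilde O(1+\sum_X\delta(X))$.*

The space bound in [NIIBT16] is in terms of the LZ77 size, which is $\tilde O(\delta)$ by [RRRS13].

**Fact 4** (signature grammars [MSU97, NIIBT16]; see also [CM07]). *There is a random map $G$ from strings to sets of $\tilde O(1)$-bit keys, with an $\tilde O(1)$-bit seed, such that whp:*

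1. *$G(X)$ consists of the rules of a run-length grammar of depth $O(\log n)$ for $X$, and a root key holding the start symbol and $|X|$. Distinct strings have distinct root keys.*
2. *$|G(X)|=\tilde O(1+\delta(X))$ and $|G(X)\triangle G(Y)|=\tilde O(\mathrm{ed}(X,Y))$.*
3. *$G(X)$ is computed in one pass, in $\tilde O(1+|X|)$ time and $\tilde O(|G(X)|)$ space.*

This is the usual alternation of run-length encoding and locally consistent parsing, with each nonterminal named by a hash of its rule. Given such grammars, LCE queries take $\tilde O(1)$ time after near-linear preprocessing, by binary search on Karp–Rabin fingerprints.

**Fact 5** ([LV89]). *Assume $\tilde O(1)$-time LCE queries on $X$ and $Y$.*

*(a) In $\tilde O(\beta^2)$ time and $O(\beta)$ space, one can find all prefixes, or all suffixes, of $Y$ within distance $\beta$ of $X$, with their distances.*

*(b) Suppose $Y$ arrives online. Starting at any moment, and for $O(k)$ consecutive arrivals, one can report without delay the distance from $X$ to $Y$, or to the closest suffix of $Y$, capped at $k+1$. This takes $\tilde O(k^2)$ total time and $O(k)$ space.*

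In (b), only $O(k)$ diagonals of the dynamic programming table matter. The furthest-reaching method gives the current column on these diagonals, and each further column takes $\tilde O(k)$ time.

## 3 Cutting Strings into Blocks

Fix $\kappa\ge1$. For each power of two $\ell$, sample the strings of length $\ell$, through their fingerprints, at rate $1/(\kappa\ell)$. A string is *clean* if none of its substrings is sampled. It is *marked* if it is sampled but none of its proper substrings is. A position $u$ is a *cut* of $X$ if $X[0..u)$ has a marked suffix. If there are $r$ cuts, they split $X$ into *blocks* $X_0,\dots,X_r$, of which the last may be empty.

Let $Y=Z[a..t)$. The cuts are *compatible* for $X$ and $Y$ if the cuts of $Z$ in $(a..t]$ split $Y$ into exactly $r+1$ parts $Y_0,\dots,Y_r$, and $\sum_i\mathrm{ed}(X_i,Y_i)=\mathrm{ed}(X,Y)$.

**Lemma 6.** *There is $\gamma=\Theta(\log n)$ such that:*

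*(a) Whp every block has $\delta=O(\kappa\log n)$. The expected number of cuts of $X$ is at most $2|X|/\kappa$.*

*(b) Whp the cuts are found online in $\tilde O(1)$ amortized time per letter and $\tilde O(\kappa)$ space.*

*(c) The cuts are compatible for $X$ and $Y$ except with probability at most $\gamma(\mathrm{ed}(X,Y)+1)/(20\kappa)$.*

*Proof.* (a) Whp each clean fragment has $d_\ell=O(\kappa\ell\log n)$ for all powers of two $\ell$. Since $d_{\ell'}\le d_\ell+\ell$ for $\ell'\le\ell$, it has $\delta=O(\kappa\log n)$. A block without its last letter is clean, as otherwise a marked string would end strictly inside the block. A position is a cut with probability at most $\sum_\ell1/(\kappa\ell)\le2/\kappa$.

(b) Store the longest clean suffix using Fact 3. Maintain its fingerprint and those of its suffixes of power-of-two lengths. After appending a letter, test the latter suffixes. The new position is a cut exactly when one of them is sampled. In that case keep only the last $\ell-1$ letters, where $\ell$ is the shortest sampled length.

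(c) Fix an optimal alignment, of cost $d$. Consider the length-$\ell$ fragments of $X$, and those of $Z$ that end in $(a..t]$. Only $O((d+1)\ell)$ of them start before $a$ or are not intact. Over all $\ell$, the probability that one of these is sampled is $O((d+1)\log n/\kappa)$. Otherwise, the alignment pairs up the marked fragments. Their ends are then points of the alignment, and we split it at those points. ∎

## 4 Encoding the Blocks

### 4.1 A gap fingerprint in almost linear time

The following is a sampled form of the Ostrovsky–Rabani recursion [OR07], arranged so that it can be evaluated with sliding histograms.

**Lemma 7.** *Let $b\ge2$, and let $D\le m$ be a power of two. For some $\Lambda=b(\log n)^{O(1+\log_b m)}$, there is a random function $F$, with $\tilde O(1)$-bit seed and values, such that*

1. *$\Pr[F(X)\ne F(Y)]\le\Lambda\cdot\mathrm{ed}(X,Y)/D$;*
2. *if $\mathrm{ed}(X,Y)\ge D$, then $F(X)\ne F(Y)$ whp.*

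*Given access to $X$, the value $F(X)$ is computed in $\tilde O(b^2(|X|+D))$ time and $\tilde O(bD)$ space.*

*Proof.* For a string $W$ of length $2b^i$, call its first half the *core*. We define a set of tokens $\Phi_i(W)$. For each power of two $s\le D$, let $H_i^s(W)$ be the set fingerprint of the tokens kept by a sampler of rate $\min(1,c_0\log n/s)$, where $c_0$ is a large constant. Each pair $(i,s)$ uses independent randomness.

Let $\Phi_0(W)=\{W[0]\}$. For $i\ge1$, put $L=b^{i-1}$. For $0\le a<b$ and each power of two $s\le\min(D,L)$, form the multiset
$$\mathcal A_{a,s}(W)=\{H_{i-1}^s(W[aL+u..aL+u+2L)) : 0\le u<s\}.$$
The set $\Phi_i(W)$ contains the token $(a,s,v,j)$ whenever $v$ occurs at least $j\ge1$ times in $\mathcal A_{a,s}(W)$.

*Distant strings.* We show by induction that if the cores of $W$ and $W'$ are at distance at least $s$, then $H_i^s(W)\ne H_i^s(W')$ whp. The case $i=0$ is clear.

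For $i\geq1$, let $e_a$ be the distance between the $a$-th length-$L$ segments of the two cores, so $\sum_a e_a\ge s$. If $e_a\ge1$, let $s_a$ be the largest power of two not exceeding $\min(D,(e_a+4)/5)$. Note that $s_a\le L$. Shifting both segments by less than $s_a$ leaves their distance at least $e_a-4(s_a-1)\ge s_a$. By induction, $\mathcal A_{a,s_a}(W)$ and $\mathcal A_{a,s_a}(W')$ are disjoint. Therefore
$$|\Phi_i(W)\triangle\Phi_i(W')|\ge\sum_a2s_a\ge\min\Big(D,\sum_a e_a/5\Big)\ge s/5,$$
and whp the sampler keeps a differing token.

*Close strings.* We show that $\mathbb E|\Phi_i(W)\triangle\Phi_i(W')|\le C_i d$, where $d=\mathrm{ed}(W,W')$ and $C_0=2$. Fix an optimal alignment. Suppose that it takes position $aL$ to $aL+\theta_a$ and spends $d_a$ on $W[aL..aL+3L)$. Then $|\theta_a|\le d$ and $\sum_a d_a\le3d$.

Pair the shift $u$ in $W$ with the shift $u+\theta_a$ in $W'$ whenever both lie in $[0..s)$. At most $d$ shifts remain unpaired. Paired windows are at distance at most $3d_a$, because the image of the first has both endpoints within $d_a$ of those of the second. So the pair $(a,s)$ contributes at most
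$$2d+2s\cdot\frac{c_0\log n}{s}\cdot 3d_a\,C_{i-1}$$
differing tokens in expectation. Summing gives $C_i=O(b\log n+C_{i-1}\log^2n)$.

Let $I$ be least with $b^I\ge3m$. Pad $X$ with a new letter to length $2b^I$ and apply $H_I^D$; this defines $F(X)$. The padded strings are at distance at most $2\,\mathrm{ed}(X,Y)$, and their cores are at distance at least $\mathrm{ed}(X,Y)$. Both properties follow.

*Evaluation.* A call $(i,p)$ returns $H_i^s$, for all $s$, on the windows that start in $[p..p+(I-i)D]$. It makes the calls $(i-1,p+ab^{i-1})$ one after another. After each, it slides the histograms over the returned values and adds their tokens to the fingerprints. One slide changes at most two tokens, so the call takes $\tilde O(bD)$ time apart from recursion. Calls with $p\ge|X|$ see only padding and return precomputed constants. There are at most $|X|/b^i+1$ other calls at level $i$.

Stop the recursion at the least $i$ with $b^i\ge D$. Such a call evaluates all lower levels at all $\tilde O(b^i)$ positions involved, again by sliding. This takes $\tilde O(b^{i+1})$ time and $\tilde O(b^i)$ space. Since $b^i\le bD$, the bounds follow. ∎

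### 4.2 The encoding

From now on, $\eta=1$ in case (a) of Theorem 1, and $\eta$ is as stated in case (b).

**Lemma 8.** *There is $\kappa\ge\gamma(k+1)$, with $\kappa=\tilde O(k^2)$ in case (a) and $\kappa=\tilde O(k\eta)$ in case (b), and a random map $E$ from strings to $\{0,1\}^M$, with $M=\tilde O(\kappa)$, as follows. Let $X$ and $Y$ have $\delta=O(\kappa\log n)$.*

1. *The expected Hamming distance of $E(X)$ and $E(Y)$ is at most $(\kappa/k)\,\mathrm{ed}(X,Y)$.*
2. *$E(X)$ is computed in $\tilde O(\eta(|X|+\kappa))$ expected time.*
3. *Whp, from the $w$ nonzero bits of $E(X)\oplus E(Y)$, one computes $v=\min(\mathrm{ed}(X,Y),k+1)$ in $\tilde O(\eta(1+w+v^2))$ time, and $\big||X|-|Y|\big|$ in $\tilde O(1+w)$ time.*
4. *Whp, $G(X)$ is recovered from $E(X)$ in $\tilde O(\kappa)$ time.*

*Whp, all procedures use $\tilde O(\kappa)$ space, including the seed.*

*Proof.* In case (a), let $b$ be the least power of two above $k$. In case (b), let $b=2^{\lceil\sqrt{\log m\log\log n}\rceil}$. Let $h$ be least with $b^h>k$. Put $D_j=b^{h-j}$ and $\kappa_{j+1}=\gamma D_j$. The value $\kappa_0=\kappa$ is fixed below.

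Let $F_0$ be constant, and let $F_h$ be a Karp–Rabin fingerprint. For $0<j<h$, let $F_j$ come from Lemma 7 with $D=D_j$. In case (a) we have $h=1$, so Lemma 7 is not used and we set $\Lambda=1$. For every $j$, whp,
$$F_j(X)=F_j(Y)\ \text{ and }\ \mathrm{ed}(X,Y)\le k\quad\Longrightarrow\quad\mathrm{ed}(X,Y)<D_j. \tag{2}$$

*Construction.* We define $E_h,\dots,E_0=E$, together with bounds $S_j$ on the expected number of bits changed per edit. The encoding $E_j(X)$ consists of the following tables from Lemma 2.

- The *own table* holds $\{(F_j(X),x):x\in G(X)\}$. We call $F_j(X)$ the *label*. The capacity is $\tilde O(\kappa_j)$, enough for two strings with $\delta=O(\kappa_j\log n)$.
- If $j<h$, there are $R=\Theta(\log n)$ independent *child tables*, of capacity $10S_{j+1}D_j$. Each has its own cuts with parameter $\kappa_{j+1}$ and its own copy of $E_{j+1}$. It holds the key $(i,u)$ whenever bit $u$ of $E_{j+1}(X_i)$ is set. It also holds one key giving the number of blocks.

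*Property 1.* Let $d=\mathrm{ed}(X,Y)\ge1$. If the labels agree, the own tables differ in $\tilde O(d)$ bits by Fact 4. The labels never differ for $j=0$. For $j\ge1$ they differ with probability at most $\Lambda d/D_j$, and then at most $\tilde O(\kappa_j)=\tilde O(bD_j)$ bits differ.

If the cuts of a child table are compatible, the table changes in $\tilde O(S_{j+1}d)$ bits in expectation. They are incompatible with probability at most $d/D_j$, and the whole table has $\tilde O(S_{j+1}D_j)$ bits. We may therefore take $S_j=\tilde O(\Lambda b+S_{j+1})$, and we also require $S_j\ge\max(b,RS_{j+1})$. This gives $S_0=\Lambda b(\log n)^{O(h)}$.

Set $\kappa=\gamma S_0D_0$. This value has the stated order, and Property 1 holds. All tables, and the seeds of all $O(R^h)$ copies, have size $\tilde O(\kappa)$.

*Property 2.* Encode the children one at a time, storing each table as a dictionary of its nonzero bits. Only one string per level is active, so the space is $\tilde O(\kappa)$. Each level multiplies the total length processed, and the number of bit flips, by $\tilde O(1)$. In case (b), each fingerprint $F_{j+1}$ also has an additive cost of $\tilde O(b^2D_{j+1})$. This is absorbed, because $X$ has at most $2|X|/\kappa_{j+1}+1$ children per table in expectation.

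*Properties 3 and 4.* Property 4 follows by decoding the own table. For Property 3, linearity gives us the tables of the symmetric differences. If $X\ne Y$, the own table reveals both root keys, and hence the difference of the lengths. Define a value recursively.

- If the difference is zero, the value is $0$.
- If the own table shows two labels, it reveals both grammars. The value is the edit distance of the two strings.
- Otherwise $j<h$. Discard the child tables that fail to decode or that show different numbers of blocks. For each remaining table, sum the values of $E_{j+1}(X_i)\oplus E_{j+1}(Y_i)$ over $i$. The value is the least sum, or $\infty$ if no table remains.

By induction, the value is at least $\mathrm{ed}(X,Y)$. Suppose that $\mathrm{ed}(X,Y)\le k$ and that the labels agree. By (2), $\mathrm{ed}(X,Y)<D_j$. By Lemma 6(c) and Markov's inequality, each child table independently has compatible cuts and is within capacity with probability at least $4/5$. Whp some table has both properties, and by induction its sum equals $\mathrm{ed}(X,Y)$.

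It remains to compute the value quickly. A call with budget $\beta$ returns the value capped at $\beta+1$. With two labels, this takes $\tilde O(w+\beta^2)$ time by Fact 5(a). For a child table, process the nonzero children in turn. Give each the budgets $1,2,4,\dots,\beta$ until one suffices, and abandon the table once its sum exceeds $\beta$. The final budgets add up to $O(\beta)$. By Lemma 2, the children have at most $w$ nonzero bits in total. By induction, a call takes $(\log n)^{O(h)}(w+\beta^2)$ time. Doubling the budget at the top level gives the claim. ∎

From here on, $P$ and $T$ are cut with this parameter $\kappa$, independently of $E$. Until Section 7 we assume $|T|\le3m$.

## 5 Pattern with Cuts

### 5.1 Mismatches on demand

We use multi-stream dictionary matching [GKP18, Theorem 1]. For a dictionary of $g$ strings of equal length, it identifies whp which string, if any, ends at the latest letter of each stream. It needs $\tilde O(g)$ shared space, $\tilde O(1)$ space per stream, and $\tilde O(1)$ time per letter. The next lemma repackages the residue technique of [PP09, CFPSS16, GKP18], which is also used in [GKKP20].

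**Lemma 9.** *For a binary pattern of length $m'=n^{O(1)}$ and a threshold $K$, a binary stream can be processed in $\tilde O(K)$ space and $\tilde O(1)$ time per bit, supporting the following query in $\tilde O(K)$ time whp: list the mismatches between the pattern and the last $m'$ bits, or report that there are more than $K$.*

*Proof.* If $m'$ is below a suitable bound $\tilde O(K)$, store the pattern and the window. Otherwise, for a modulus $z$, split the pattern and the stream into residue classes modulo $z$. The pattern classes have at most two lengths, so two dictionaries suffice. At a query, their latest answers show which classes contain a mismatch.

Choose $\Theta(\log n)$ random primes $p=\Theta(K\log^2n)$. With a suitable constant, each separates a fixed position from any $K$ others with probability at least $1/2$. Use the moduli $p$ and $p\ell$, where $\ell$ ranges over the first $\lceil\log_2 m'\rceil$ primes.

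A class modulo $p$ contains exactly one mismatch if and only if, for every $\ell$, exactly one of its subclasses modulo $p\ell$ contains a mismatch. The Chinese remainder theorem then locates it. Let $U$ be the set of mismatches found with the first half of the random primes. If there are at most $K$ mismatches, whp $U$ contains them all.

Return $U$ if $|U|\le K$ and, for each remaining random prime, $U$ meets every class that contains a mismatch. These primes are independent of $U$, so a mismatch outside $U$ is detected whp. ∎

### 5.2 The algorithm

**Fact 10** ([CKW20, Theorems 3.1 and 3.2]). *Let $|T'|\le\frac32|P'|$ and $d\ge1$, and suppose that $T'$ both starts and ends with a $d$-mismatch occurrence of $P'$. Then either there are $O(d)$ such occurrences in $T'$, or there is a string $Q$ with two properties: $P'$ and $T'$ are within Hamming distance $O(d)$ of prefixes of $Q^\infty$, and all the occurrences start at multiples of $|Q|$.*

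**Lemma 11.** *Fix cuts for which the bounds on $\delta$ in Lemma 6 hold. Suppose that $P$ has $r\ge1$ cuts and $T$ has $N$ cuts. There is a streaming algorithm with $\tilde O(\kappa)$ space and expected time*
$$\tilde O\big(\eta\,(m+(N+1)\kappa+\min(Nk^2,k^4))\big)$$
*that whp never reports less than $e(t)$. If $\mathrm{ed}(P,T[a..t))=e(t)\le k$ and the cuts are compatible for these two strings, it reports $e(t)$ with probability at least $4/5$.*

*Proof.* At time $t$, let $T_j$ be the last completed block, ending at the cut $u\le t$. We aim to report the following sum, capped at $k+1$:
$$\min_{Y\text{ a suffix of }T_{j-r+1}}\mathrm{ed}(P_0,Y)\;+\;\sum_{i=1}^{r-1}\mathrm{ed}(P_i,T_{j-r+1+i})\;+\;\mathrm{ed}(P_r,T[u..t)). \tag{3}$$
This is the cost of an alignment, so it is at least $e(t)$. For compatible cuts it equals $e(t)$.

Apply Lemma 9 with $K=M+10\kappa$ to the pattern $0^ME(P_1)\cdots E(P_{r-1})$ and the stream $E(T_0)E(T_1)\cdots$. Query it after each block. A successful query gives $E(T_{j-r+1})$ and all the differences $E(P_i)\oplus E(T_{j-r+1+i})$. In the compatible case, it succeeds with probability at least $9/10$, by Lemma 8(1) and Markov's inequality.

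Call $j$ *plausible* if the query succeeds and all of the following hold:

- at most $k$ of the middle pairs differ, and their length differences sum to at most $k$;
- $|T_{j-r+1}|\ge|P_0|-k$;
- the next block $T_{j+1}$ reaches length $|P_r|-k$.

These three conditions are necessary for (3) to be at most $k$. By Lemma 8, they are checked in $\tilde O(\kappa)$ time per block. We report $k+1$ until $j$ is known to be plausible.

At that moment we evaluate all but the last term of (3), one by one, stopping if the sum exceeds $k$. The middle terms use Lemma 8(3). The first term uses the stored grammar of $P_0$, Lemma 8(4), and Fact 5(a). Each result is stored in a cache, under the fingerprint of the bit string from which it was computed and a flag for the first term. The cache has $Ck$ entries, for a large constant $C$, and is emptied when full.

The last term matters only for the $2k+1$ lengths nearest to $|P_r|$. We keep the block that followed the previous plausible index, together with its answers. While the current block is a prefix of the stored one, we reuse these answers. Once it is not, we start Fact 5(b).

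*Complexities.* The space is $\tilde O(\kappa)$. Cutting, encoding, queries, and the decoding work that is linear in $w$ cost $\tilde O(\eta(m+(N+1)\kappa))$ in expectation. The remaining work is $\tilde O(\eta k^2)$ per plausible index, because we stop once the sum exceeds $k$. It is also $\tilde O(\eta k^2)$ per *miss*, where a miss is a cache miss or a use of Fact 5(b). We show that there are $O(k^2)$ misses. We may assume $m\ge6k$, since otherwise $Nk^2=O(k^3)$.

For a plausible $j$, the blocks $T_{j-r+1},\dots,T_{j+1}$ contain at least $m-3k\ge m/2$ letters. As $|T|\le3m$, the plausible indices lie in $O(1)$ ranges of diameter at most $(r+1)/2$. Regard blocks as symbols, with $P_0$ and $P_r$ as two new symbols. Each plausible index is then a $(k+2)$-mismatch occurrence of a pattern of length $r+1$. Apply Fact 10 to each range.

A range with $O(k)$ occurrences makes $O(k^2)$ requests in all. In any other range, call a position of the pattern or the text a *defect* if it differs from $Q^\infty$. There are $O(k)$ defects. Each request concerns a mismatch, so it involves a defect.

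If it involves exactly one defect, its cache key is determined by that defect. Call these $O(k)$ keys *regular*. Two given defects face each other in at most one occurrence. So, over all ranges, there are $O(k^2)$ requests for keys that are not regular. For large $C$, at least half the keys in a full cache are not regular. Hence there are $O(k^2)$ cache misses.

Finally, within such a range the blocks $T_{j+1}$ all lie in one residue class modulo $|Q|$. They are equal except at defects, so Fact 5(b) is used $O(k)$ times. ∎

## 6 Pattern without Cuts

**Lemma 12.** *Suppose that $|T|\le3m$ and that LCE queries on $P$ and the received part of $T$ take $\tilde O(1)$ time. There is an online algorithm with $O(k)$ extra space and $\tilde O(m+\min(mk,k^4))$ time that is idle until $m-k$ letters have arrived. It never reports less than $e(t)$, and for each fixed $t$ it reports $e(t)$ with probability at least $4/5$.*

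The rest of this section proves Lemma 12. Split the positions $t\ge m-k$ into *groups* of $k$ consecutive positions. To *verify* a group is to apply Fact 5(b) to it, at cost $\tilde O(k^2)$. Verification may begin in the middle of a group.

If $m<Ck^3$ for a large constant $C$, verify every group. Otherwise, we will verify $O(k^2)$ groups and spend $\tilde O(m+k^4)$ time on other work.

**The anchor.** Let $\lambda=\lfloor m/(20k)\rfloor$. Choose $A=P[x..x+\lambda)$ uniformly among $10k$ disjoint fragments of $P[0..m-2k)$, and let $q$ be its shortest period. Call $t$ a *candidate* if $A$ occurs in $T$ at a position $p$ with $|p-(t-m+x)|\le k$. At all other positions we report $k+1$.

If $e(t)\le k$, a fixed optimal alignment leaves $A$ intact with probability at least $9/10$, and then $t$ is a candidate by (1). The candidates of a group are found at its start with $O(k)$ LCE queries, since the letters involved have already arrived. Occurrences of $A$ are at least $q$ apart, which gives the following bound.

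**Observation 13.** *An interval of $\ell$ positions meets $O(1+\ell/(q+k))$ groups that contain candidates.*

Let $C'$ be a large constant. If $q>m/(C'k)$, only $O(k)$ groups contain candidates, and we verify them. So assume $q\le m/(C'k)$.

A *run* is a maximal fragment of $T$ that has period $q$ and contains $A$. Runs have length at least $\lambda$ and overlap by less than $q\le\lambda/2$, so there are $O(k)$ of them. The occurrences of $A$ relevant to one group are less than $3k\le\lambda-q$ apart, so they lie in one run.

**Violations and stops.** A *violation* in $X$ is a fragment $X[y-q..y]$ whose first and last letters differ. Scanning rightwards from a given position, greedily select disjoint violations that end as early as possible. Call their last positions $y_1<y_2<\cdots$ the *stops*. Each stop is found with one LCE query.

In every scanned prefix, the greedy choice gives a largest family of disjoint violations. Moreover, every violation in the scanned part ends in $[y_j..y_j+q]$ for some $j$.

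### 6.1 Many violations

Suppose that $P[x..m-2k)$ has $10k$ disjoint violations. The case where $P[0..x+\lambda)$ has that many is symmetric, with leftward scans.

Let $x_1,x_2,\dots$ be the stops of $P$ from $x$, and choose $i\in[1..10k]$ uniformly. Consider a group that starts at $t_0$ and contains candidates. Compute the first $11k$ stops $y_j<t_0$ of $T$ from a relevant occurrence of $A$. Verify the group if one of them satisfies
$$|y_j-(t_0-m+x_i)|\le q+2k.$$
Otherwise report $k+1$. The test takes $\tilde O(k)$ time.

Let $e(t)\le k$. With probability at least $4/5$, a fixed optimal alignment leaves both $A$ and $P[x_i-q..x_i]$ intact. Suppose that it takes $x$ to $p$ and $x_i$ to $y$. Then $y<t_0$, and $y\in[y_j..y_j+q]$ for some $j$. At least $j-k$ of the first $j$ selected violations of $T$ are intact. They correspond to disjoint violations in $P[x..x_i]$, so $j\le i+k\le11k$. By (1), the group is verified.

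The stops depend only on the run that contains $p$. For each run and each $j$, Observation 13 allows $O(1)$ verified groups. The total is $O(k^2)$.

### 6.2 Few violations

In the remaining case, $P$ has at most $22k$ disjoint violations. We compute $e(t)$ exactly for every candidate, usually by copying $e(t-q)$.

For a string $Z$, let $\mu(Z)$ be its least edit distance to a string with period $q$. Let $\nu(Z)\ge\mu(Z)$ be the same minimum, restricted to strings with the same first $q$ and last $q$ letters as $Z$. The $\mu$-values of disjoint fragments of $X$ sum to at most $\mu(X)$. If $Z'$ extends $Z$ by $q$ letters on each side, then
$$\mu(Z')\ge\min(\mu(Z)+1,\ \nu(Z')). \tag{4}$$
Indeed, if $\mu(Z')=\mu(Z)$, an optimal alignment for $Z'$ spends nothing on the added letters.

The value $\min(\nu(Z),2k+1)$ is computed in $\tilde O(k^2)$ time. Apply Fact 5(a) to $Z$ and $U^\infty$, where $U=Z[0..q)$, and check which of the prefixes found end with the last $q$ letters of $Z$. An LCE query on $U^\infty$ reduces to $O(1)$ ordinary ones.

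**Zones.** Given a string $X$ with $O(k)$ stops and a limit $\beta\le2k$, we build disjoint fragments called *zones*, each with a counter $c(Z)$. The *initial zones* are the fragments $[y_j-q..y_j+q]$, clipped to $X$ and merged where they overlap. Their counters are $0$. Every violation lies inside a zone.

A zone is *outer* if it is less than $q$ letters from an end of $X$, and *inner* otherwise. While the counters sum to at most $\beta$ and some inner zone $Z$ has $c(Z)<\nu(Z)$, do the following.

- If another zone is less than $q$ letters away, merge the two, including the letters between them, and add their counters.
- Otherwise, extend $Z$ by $q$ letters on each side to $Z'$, and set $c(Z')=\min(c(Z)+1,\nu(Z'))$.

By (4), $c(Z)\le\mu(Z)$ always holds. An extension either increments the counter or makes it equal to $\nu$. In the latter case, the zone is not extended again before a merge. So there are $O(k)$ steps, taking $\tilde O(k^3)$ time and $O(k)$ space. For the same reason, a zone containing $g(Z)$ stops satisfies
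$$|Z|=O\big(q\,(c(Z)+g(Z))\big). \tag{5}$$
Call $X$ *heavy* if the final counters sum to more than $\beta$. If $X$ is not heavy, every inner zone has $c(Z)=\mu(Z)=\nu(Z)$.

**Walks.** Zones allow us to build alignments. Suppose that $X[i..i+q)=Y[j..j+q)$. We move $(i,j)$ leftwards and preserve this equality.

Suppose first that $X[i..i+q)$ is a suffix of a zone $Z$. Let $W$ attain $\nu(Z)$, and assume that the $|W|$ letters of $Y$ before position $j+q$ avoid the zones of $Y$. These letters spell $W$, since a string with period $q$ is determined by its length and its last $q$ letters. We *jump* to the starts of $Z$ and $W$. Zones of $Y$ are treated symmetrically.

In all other cases, we decrement $i$ and $j$. The equality is preserved because all violations lie in zones.

Removing a common prefix does not change edit distance. Hence the two fragments traversed are at distance at most the sum of $\nu(Z)$ over the jumps. Taking $Y$ to have period $q$ gives a useful special case: if all violations of a fragment $X'$ lie in zones contained in $X'$, then
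$$\mu(X')\le\sum_{Z\subseteq X'}\nu(Z). \tag{6}$$

**The algorithm.** Compute the zones of $P$ with limit $k$. Scan $T$ for stops from its beginning, retaining the last $27k+1$. Let $J_t$ be the set of stops in $[t-m-2k..t)$.

An occurrence ending at $t$ contains at most $23k$ disjoint violations. At most $3k+1$ further stops of $J_t$ belong to violations that start before it. So if $|J_t|>27k$, we may report $k+1$.

Fix $\Delta=C''kq$, with $C''$ large enough for two properties. First, the zones built from at most $27k$ stops have total length at most $\Delta/2$. Second, the first $\Delta$ letters of $P$ contain $k+1$ disjoint length-$q$ fragments outside the zones, and so do the last $\Delta$ letters. For large $C'$ we have $4\Delta<m$.

Call $t$ *calm* if $t\ge m+2k$, $|J_t|\le27k$, and $J_t\subseteq[t-m+2\Delta..t-2\Delta]$. On a *calm interval*, meaning a maximal interval of calm positions, $J_t$ is constant. At the start of each calm interval we build *text zones* in $T[t-m..t)$ from $J_t$. If $P$ is heavy, we take the initial zones. Otherwise we run the procedure with limit $2k$. For every $t$ in the interval, the text zones lie in $[t-m+\frac32\Delta..t-\frac32\Delta]$.

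If the procedure finds the text heavy, we *reject* the interval and report $k+1$ throughout. To see that this is correct, apply (6) to the part of $P$ outside its outer zones. It gives $\mu(P[\Delta..m-\Delta))\le k$. If $e(t)\le k$, the image of this fragment has $\mu\le2k$. But that image contains all text zones, whose counters sum to more than $2k$.

Call a calm position $t$ *far* if, with $P$ placed at $[t-m..t)$, every pattern zone is more than $2k$ letters from every text zone.

**Lemma 14.** *If $t$ and $t'=t\pm q$ are far and lie in the same calm interval, which is not rejected, then $e(t)=e(t')$.*

*Proof.* By symmetry, it suffices to assume $e(t)\le k$ and prove $e(t')\le e(t)$. Fix an optimal alignment for $t$. By (1), it aligns each pattern zone and each text zone with a fragment that has period $q$, and these parts of the alignment are disjoint. It therefore pays at least $\mu(Z)$ for each zone $Z$. In particular, $P$ is not heavy. So $\mu=\nu$ on all inner pattern zones and on all text zones.

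Choose intact length-$q$ fragments $U_L$ and $U_R$ outside the zones, within the first and the last $\Delta$ letters of $P$ respectively. All text zones are aligned between them, and all pattern zones between them are inner. We build an alignment for $t'$ in three parts.

*The suffix.* The fragment $T[\min(t,t')-\Delta-k..\max(t,t'))$ has period $q$. So the part of the alignment from $U_R$ onwards can be translated by $t'-t$ at the same cost.

*The middle.* Walk leftwards from $U_R$ and its new image until $U_L$ is reached. The jumps cost $\sum\nu(Z)=\sum\mu(Z)$ in total, which is at most the original cost of this part. The accumulated cost thus never exceeds $k$, so the walk obeys (1) for $t'$. Since $t'$ is far, the letters opposite each jump avoid the zones, as the walk requires.

*The prefix.* The original alignment takes the prefix of $P$ ending with $U_L$ to a text fragment that has period $q$ and ends with $U_L$. Consider the text fragment of the same length that ends with the new image of $U_L$. It lies in $[t'-m-2k..t'-m+\Delta+k)$, so it also has period $q$. The two fragments are therefore equal, and this part of the alignment can be reused. ∎

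Consider a candidate $t$ for which we have not already decided to report $k+1$. We copy the answer from $t-q$ if three conditions hold:

1. $t-q$ is a candidate;
2. $t$ and $t-q$ lie in the same calm interval;
3. the latest *separation test* succeeded.

The separation test is made at the start of each group and of each calm interval. It checks in $O(k)$ time that pattern zones and text zones are more than $3k+q$ letters apart. It thus ensures that $t$ and $t-q$ are far. If one of the conditions fails, we verify the rest of the group.

By Lemma 14 and induction, every candidate receives its exact value. Any $q$ consecutive positions contain $O(k)$ candidates, so the stored answers fit in $O(k)$ space.

**Complexities.** Call a stop *relevant* if it belongs to some $J_t$ with $|J_t|\le27k+1$. Since $|T|\le3m$, the windows of such positions $t$ are covered by $O(1)$ of these windows. So there are $O(k)$ relevant stops. Every calm interval but the first begins when a relevant stop leaves $J_t$ or reaches distance $2\Delta$ from $t$. There are therefore $O(k)$ calm intervals, and building their zones costs $\tilde O(k^4)$.

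We count the verified groups using Observation 13.

*Condition 1 fails.* Then the occurrence of $A$ that makes $t$ a candidate is the first in its run. This accounts for $O(k)$ groups.

*Condition 2 fails.* Then $t<m+2k$, or $t$ is among the first $q$ positions of a calm interval, or a relevant stop is within $O(\Delta)$ of $t$ or $t-m$. These positions form $O(k)$ intervals of length $O(kq)$, which gives $O(k^2)$ groups.

*Condition 3 fails.* We claim that the union of the text zones, over all calm intervals that are not rejected, has $O(k)$ components and total length $O(kq)$. The first bound holds because every zone contains a relevant stop. The second is immediate if $P$ is heavy.

If $P$ is not heavy, (6) gives $\mu(T[t-m..t))\le2k$ for every position $t$ of these intervals. Divide time into $O(1)$ spans of length at most $m/2$. Within a span, the windows $T[t-m..t)$ of the first and last such positions overlap in at least $m/2$ letters. So every zone used during the span lies in one of these two windows. It follows that any family of disjoint text zones has $\sum\mu(Z)=O(k)$, and hence total length $O(kq)$ by (5). A minimal family of intervals covering the union splits into two disjoint families, which proves the claim.

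The pattern zones also number $O(k)$ and have total length $O(kq)$. Hence the positions where Condition 3 fails lie in $O(k^2)$ intervals of total length $O(k^2(q+k))$. This gives $O(k^2)$ groups and completes the proof of Lemma 12. ∎

## 7 Proof of Main Theorem

Cover the text by *chunks* of length at most $3m$ that start at the multiples of $m$. Every occurrence has length less than $2m$ and so lies in a chunk. At any time, $O(1)$ chunks are active.

One *trial* chooses the cuts and the encoding, preprocesses $P$ once, and treats each chunk as a separate text.

- If $P$ has a cut, the trial runs Lemma 11.
- Otherwise, it stores $P$ and the current text block by Fact 3, in $\tilde O(\kappa)$ space. It runs Lemma 12 on each block as a separate text.

A chunk has $O(m/\kappa)$ cuts in expectation. The expected number of its blocks that reach length $m-k$ is $O(1)$. For $k\le m/2$ this follows from the length of the chunk, and for $k>m/2$ it follows from $\kappa\ge k$. In both cases of the trial, a chunk therefore takes expected time
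$$\tilde O\big(\eta\,(m+\kappa+\min(mk,k^4))\big).$$
In case (a), the term $\kappa=\tilde O(k^2)$ is absorbed by the minimum. In case (b), it is absorbed by adjusting the constant in $\eta$. If a trial exceeds ten times this bound on a chunk, or exceeds its space bound, it reports $k+1$ for the rest of that chunk.

Whp, no trial ever reports less than $e(t)$. Fix $t$ with $e(t)\le k$, an optimal occurrence $T[a..t)$, and a chunk that contains it. By Lemma 6(c), the cuts are compatible except with probability $1/20$. If they are compatible and $P$ has no cuts, the occurrence lies within the current block. So, given compatible cuts, Lemma 11 or Lemma 12 yields $e(t)$ except with probability $1/5$. The trial is stopped with probability at most $1/10+o(1)$. Hence it reports $e(t)$ with probability greater than $1/2$.

Run $\Theta(\log n)$ independent trials, and report the minimum over all trials and active chunks. Whp every answer is correct. The space is $\tilde O(\kappa)$, and summing the time over the $O(n/m)$ chunks gives the bounds of Theorem 1. ∎
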